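\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{yauconjecture}{Yau's conjecture for self-shrinkers}
\newtheorem{problem}{Problem}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sphere}{\mathbb{S}}
\newcommand{\cL}{\mathcal L}
\newcommand{\bL}{\overline{\mathcal L}}
\newcommand{\dv}{\operatorname{div}_\rho}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\tube}[1]{\bigl\langle\!\bigl\langle #1\bigr\rangle\!\bigr\rangle}

\title[Embedded self-shrinkers with $|A|^2\le2$]{Rigidity of Properly Embedded Self-Shrinkers with $|A|^2\le 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

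\begin{document}

\begin{abstract}
We prove that a complete properly embedded self-shrinking hypersurface with
$S=|A|^2\le2$ is a hyperplane or a generalized round cylinder, in every
dimension. Li and Zhao proved this for $S<3/2$, and for $S<2$ assuming the
Gaussian analogue of Yau's first eigenvalue conjecture. Our main step is to
prove that conjecture when $S\le2$ and to identify the first eigenspace.
By compactness, the classification extends to $S\le2+\varepsilon(n)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma^n\subset\R^{n+1}$ be a smooth connected hypersurface without
boundary, with position vector $X$, unit normal $N$ and induced measure $d\mu$.
The Euclidean derivative is $D$, the Levi-Civita connection of $\Sigma$ is
$\nabla$, and $Y^T$ is the tangential part of a vector $Y$. The shape operator
is $A=-DN$, with eigenvalues $\kappa_1,\dots,\kappa_n$. Set
\[
 H=\operatorname{tr}A,\qquad S=|A|^2,\qquad \rho=e^{-|X|^2/2},\qquad
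 \cL f=\Delta f-\inner{X}{\nabla f}.
\]
We call $\Sigma$ a self-shrinker if
\begin{equation}\label{eq:shrinker}
 H+\inner XN=0 .
\end{equation}
The standard examples are the hyperplanes through the origin, with $S\equiv0$,
and the generalized round cylinders, with $S\equiv1$. The latter are the
rotated copies of $\Sphere^k(\sqrt k)\times\R^{n-k}$, $1\le k\le n$.

The upper-pinching problem asks how large $S$ must be on any other
self-shrinker. Cao--Li~\cite{CaoLi} showed that $S\le1$ and polynomial volume
growth leave only the standard examples. Ding--Xin~\cite{DX14} and
Lei--Xu--Xu~\cite{LXX} went above $1$ under a two-sided condition, the latter
with $1\le S\le1+1/18$. For constant $S$, Cheng--Wei~\cite{CW} reached $10/7$,
and Cheng--Wei--Yano~\cite{CWY} asked whether the whole interval $1<S<2$ is
excluded. With only an upper bound, Zhao~\cite{Zhao25} obtained a gap of order
$1/n$ for closed self-shrinkers. Recently Li--Zhao~\cite{LZ2} classified the
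complete immersed self-shrinking hypersurfaces with $S\le1+4/(23n+30)$; here
products of non-round shrinking curves with $\R^{n-1}$ also occur.

For embedded hypersurfaces the problem is tied to the spectral gap
\[
 \lambda_\rho(\Sigma)=\inf\left\{
 \frac{\int_\Sigma|\nabla f|^2\rho\,d\mu}{\int_\Sigma f^2\rho\,d\mu}:\
 0\ne f\in H^1(\rho\,d\mu),\ \int_\Sigma f\rho\,d\mu=0\right\}.
\]
Li--Zhao~\cite[Theorem~1.1]{LZ} proved that a properly immersed two-sided
self-shrinker with $S<1+\lambda_\rho$ is standard. If it is properly embedded,
then $\lambda_\rho\ge1/2$ by Ding--Xin~\cite{DX13} and
Brendle--Tsiamis~\cite{BT}. In this way Li--Zhao obtained rigidity for $S<3/2$,
and also for $S\le3/2$ when $n=2$. They observed that the range $S<2$ would
follow from the next statement, which remains open.

\begin{yauconjecture}
Every complete properly embedded self-shrinking hypersurface has
$\lambda_\rho=1$.
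\end{yauconjecture}

We prove as much of the conjecture as the pinching problem requires.

\begin{theorem}\label{thm:spectral}
Let $\Sigma^n\subset\R^{n+1}$ be a complete properly embedded self-shrinker
with $S\le2$. Then $\lambda_\rho(\Sigma)=1$, and every solution
$f\in H^1(\rho\,d\mu)$ of $\cL f=-f$ is the restriction of a linear function.
\end{theorem}

The description of the eigenspace lets us include the endpoint $S=2$ in our
main result.

\begin{theorem}\label{thm:main}
Let $\Sigma^n\subset\R^{n+1}$ be a complete properly embedded self-shrinker. If
\[
 S\le2\quad\text{on }\Sigma,
\]
then $\Sigma$ is a hyperplane through the origin or a generalized round
cylinder.
\end{theorem}

\begin{corollary}\label{cor:beyond}
For every $n$ there is $\varepsilon(n)>0$ such that Theorem~\ref{thm:main}
holds with $S\le2+\varepsilon(n)$ in place of $S\le2$.
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} contains Theorems~1.2 and~1.3 of \cite{LZ}, and removes
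the spectral assumption from the conditional result there in the properly
embedded case. It gives, in this class, the gap proposed by Cheng--Wei--Yano
without assuming that $S$ is constant.
\end{remark}

The proof of Theorem~\ref{thm:spectral} builds on the use of Reilly's
formula~\cite{Reilly} by Choi--Wang~\cite{ChoiWang}. For minimal hypersurfaces
of spheres, Duncan--Sire--Spruck~\cite{DSS} and Zhao~\cite{Zhao26} improved the
Choi--Wang bound by estimating the Hessian term in a tubular neighbourhood.
Closest to our argument is the work of Chen~\cite{Chen}, who proved Yau's
conjecture in the sphere when $S$ is constant. From it we take the plan of
excluding an eigenfunction $f$ orthogonal to the coordinates by testing the
Hessian of an extension against tensors in a collar, with opposite normal rays
estimated together.

Chen's estimates depend on the constancy of $S$, and we replace them as
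follows. We extend $f$ so that the gradient of the extension is
drift-harmonic, which gives an additional identity for its Hessian. We also
apply the Poincar\'e inequality of $\Sigma$ to an $\R^{n+1}$-valued function
built from $\nabla f$. The orthogonality to the coordinates says exactly that
$\nabla f$ has mean zero.

Section~\ref{sec:prelim} contains the basic identities and the facts about the
collar. Theorem~\ref{thm:spectral} is proved in Section~\ref{sec:spectral}, and
Theorem~\ref{thm:main} and Corollary~\ref{cor:beyond} in
Section~\ref{sec:pinching}. Section~\ref{sec:remarks} discusses what remains
open.

\section{Preliminaries}\label{sec:prelim}

From now on $\Sigma$ is a complete properly embedded self-shrinker with bounded
$S$. It has Euclidean volume growth~\cite{DX13}, so functions of polynomial
growth are integrable against $\rho\,d\mu$. All Lebesgue and Sobolev spaces
carry the weight $\rho$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner
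product and norm of $L^2(\Sigma,\rho\,d\mu)$, and put
$\dv T=\rho^{-1}\operatorname{div}(\rho T)$. Ambient cutoff functions show that
$(T,\nabla Z)=-(\dv T,Z)$ whenever these four tensors lie in $L^2$.

We use two known results.

\begin{theorem}[Ding--Xin~\cite{DX13}; Brendle--Tsiamis~\cite{BT}]\label{thm:half}
A complete properly embedded self-shrinker has $\lambda_\rho\ge1/2$.
\end{theorem}

\begin{theorem}[Huisken~\cite{Hu90,Hu93}; Colding--Minicozzi~\cite{CM}]\label{thm:convex}
A complete embedded self-shrinker with polynomial volume growth on which $H$
does not change sign is a hyperplane through the origin or a generalized round
cylinder.
\end{theorem}

\begin{lemma}\label{lem:basic}
The spectrum of $\cL$ is discrete, $\cL X=-X$, and
\begin{gather}
 \nabla H=AX^T,\qquad \nabla^2H=\nabla_{X^T}A+A-HA^2,\qquad \cL H=(1-S)H,
 \label{eq:H}\\
 \dv A=0,\qquad \dv\nabla^2h=\nabla\cL h+\nabla h-A^2\nabla h
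 \quad(h\in C^\infty(\Sigma)).\label{eq:div}
\end{gather}
For a smooth tangent field $Z$, put
$|dZ|^2=\sum_{i<j}(\nabla_iZ_j-\nabla_jZ_i)^2$. If $Z$, $dZ$ and $\dv Z$ lie in
$L^2$, then so does $\nabla Z$, and
\begin{equation}\label{eq:bochner}
 \|\nabla Z\|^2=\|dZ\|^2+\|\dv Z\|^2-\|Z\|^2+\|AZ\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The identity $\cL X=-X$ restates \eqref{eq:shrinker}. Differentiating
\eqref{eq:shrinker} and using $\nabla X^T=I-HA$ and the Codazzi equations gives
\eqref{eq:H} and $\dv A=\nabla H-AX^T=0$. By the Gauss equation, the
Bakry--\'Emery tensor is $\operatorname{Ric}+\nabla X^T=I-A^2$. This gives the
second identity in \eqref{eq:div}, and \eqref{eq:bochner} is the weighted
Bochner formula when $Z$ has compact support. Since $A$ is bounded, the general
case follows by cutoff.

Finally, $\dv X^T=n-|X|^2$ implies
$\|\phi X\|^2\le2n\|\phi\|^2+4\|\nabla\phi\|^2$ for $\phi\in H^1$. Together with
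Rellich's theorem, this makes the inclusion $H^1\subset L^2$ compact.
\end{proof}

The next lemma is a noncompact Gaussian version of Howard's rolling
theorem~\cite{Howard}. Its proof uses a second variation argument in the manner
of Frankel~\cite{Frankel}.

\begin{lemma}\label{lem:tube}
If $S\le r^{-2}$, then $(x,t)\mapsto x+tN(x)$ is a diffeomorphism from
$\Sigma\times(-r,r)$ onto $\{\operatorname{dist}(\cdot,\Sigma)<r\}$, and the
distance from $x+tN(x)$ to $\Sigma$ is $|t|$.
\end{lemma}

\begin{proof}
The tangent of a unit-speed geodesic $\alpha$ of $\Sigma$ turns in $\R^{n+1}$
at rate at most $1/r$. Projecting onto the tangent at the midpoint gives
\begin{equation}\label{eq:chord}
 |\alpha(l)-\alpha(0)|\ge2r\sin\frac l{2r},\qquad 0\le l\le\pi r .
\end{equation}

We claim that $d_\Sigma(x,y)\ge\pi r$ implies $|x-y|\ge2r$. Suppose not. For
small $\epsilon>0$, minimize $|x-y|+\epsilon|x|^2$ over the pairs with
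$d_\Sigma(x,y)\ge\pi r$. By properness a minimizing pair exists, and
$0<t:=|x-y|<2r$. By \eqref{eq:chord}, $d_\Sigma(x,y)>\pi r$, so the pair is a
local minimum on $\Sigma\times\Sigma$. Hence $v=(x-y)/t$ is normal at $y$, and
$v^T=-2\epsilon x^T$ at $x$.

Let $a_1,\dots,a_n$ be an orthonormal basis of $T_x\Sigma$. Let $a_i'$ and
$\nu$ be the projections of $a_i$ and $N(x)$ to $T_y\Sigma$. Then $a_i-a_i'$ is
parallel to $v$, $\sum a_i'\otimes a_i'=I-\nu\otimes\nu$ on $T_y\Sigma$, and
$|\nu|=|v^T|$. Move $x$ and $y$ along geodesics with velocities $a_i$ and
$a_i'$, and add the second derivatives. With $A_y$ computed for the normal $v$,
\eqref{eq:shrinker} gives
\begin{align*}
 0&\le-t+\inner v{x^T}+\inner{A_y\nu}{\nu}+2\epsilon(n-|x^\perp|^2)\\
  &\le-t+2\epsilon(n-|x|^2)+4\epsilon^2|x|^2/r .
\end{align*}
For $\epsilon\le r/4$ it follows that $|x|^2\le2n$ and $t\le2n\epsilon$. Along
a sequence $\epsilon\to0$, both $x$ and $y$ therefore converge to one point of
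$\Sigma$. As $\Sigma$ is embedded, this contradicts $d_\Sigma(x,y)\ge\pi r$
and proves the claim.

Now suppose $p=x+tN(x)=y+t'N(y)$ with $x\ne y$ and $|t|,|t'|<r$. By the claim,
a geodesic $\alpha$ of length less than $\pi r$ joins $x$ to $y$. We have
$\frac12(|\alpha-p|^2)''\ge1-|\alpha-p|/r$. Thus both endpoints are strict local
minima of $|\alpha-p|$, and there is an interior maximum point $x_0$, with
$R:=|x_0-p|\ge r$. One endpoint, say $y$, is at arclength $l\le\pi r/2$ from
$x_0$. Put $h=r(1-\cos(l/r))\le r$. The tangent at $x_0$ is orthogonal to
$x_0-p$, so $\inner{x_0-y}{x_0-p}\le Rh$. Also $|y-x_0|^2\ge2rh$ by
\eqref{eq:chord}. Hence
\[
 |y-p|^2\ge R^2-2(R-r)h\ge(R-r)^2+r^2,
\]
contrary to $|t'|<r$. So the map is injective. It is a local diffeomorphism
because $1-t\kappa_i>0$. The remaining assertions follow by considering nearest
points.
\end{proof}

Assume now that $S\le2$. The complement of $\Sigma$ has two components. In the
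one into which $N$ points we use the \emph{collar} coordinates
$x+zN(x)/\sqrt2$, $0\le z<1$. Put
\begin{equation}\label{eq:J}
 b_i=\frac{\kappa_i}{\sqrt2},\qquad P_i=1-zb_i,\qquad
 J=e^{-z^2/4}\prod_iP_ie^{zb_i},\qquad Q_i=\tfrac83P_i-2(1-z)b_i .
\end{equation}
Then $\sum b_i^2\le1$. By \eqref{eq:shrinker}, the Gaussian volume element of
the collar is $2^{-1/2}J\,dz\,\rho\,d\mu$. Passing to the other side of
$\Sigma$ replaces $b=(b_1,\dots,b_n)$ by $-b$. For a function $\Phi(z,b)$ we
therefore write
\[
 [\Phi]=\frac12\int_0^1\bigl(\Phi(z,b)+\Phi(z,-b)\bigr)\,dz .
\]

\begin{lemma}\label{lem:weights}
We have $J\ge1-z^2$ and, for each $i$,
\begin{align}
 \bigl[(1-z)^2P_i^2/J\bigr]&\le0.41,\label{eq:w1}\\
 \bigl[(1-z)^2Q_i^2/(2J)\bigr]&\le1.46+\tfrac34b_i^2,\label{eq:w2}\\
 \bigl[(1-z)^2J/P_i^2\bigr]&\le0.453,\label{eq:w3}\\
 \bigl[(1-b_i)^2J/P_i^2\bigr]&\le0.923.\label{eq:w4}
\end{align}
\end{lemma}

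\begin{proof}
By symmetry we may assume $\beta:=b_i\ge0$. Put $s=\beta z$ and
\[
 j(y)=(1-y)e^y,\qquad
 E(y)=\cosh y+y\sinh y=\sum_{k\ge0}\frac{2k+1}{(2k)!}y^{2k}.
\]
We need the moments $\mu_k=\int_0^1z^k\frac{1-z}{1+z}\,dz$, which are
\begin{align*}
 \mu_0&=\log4-1=0.38629\ldots,&\mu_1&=\tfrac32-\log4=0.11370\ldots,\\
 \mu_2&=\log4-\tfrac43=0.05296\ldots,&\mu_4&=\log4-\tfrac{41}{30}=0.01962\ldots.
\end{align*}

Since $-\log j(y)=\sum_{k\ge2}y^k/k$, we have $j(cz)\ge j(z)^{c^2}$ for
$|c|\le1$. Also $(1+z)e^{-z+z^2/4}\le1$ on $[0,1]$. With
$K=e^{z^2/4}j(z)^{\beta^2-1}$, these give
\begin{equation}\label{eq:K1}
 \frac1{J(z,\pm b)}\le\frac K{j(\pm s)}\le\frac{e^{z^2/4}}{j(z)}\le\frac1{1-z^2}.
\end{equation}
Next, $j(z)^{\beta^2-1}\le\beta^2+(1-\beta^2)/j(z)$ and
$(1-z^2)e^{z^2/4}\le1-\frac34z^2$. Hence
\begin{equation}\label{eq:K2}
 (1-z^2)K\le1-\tfrac34s^2 .
\end{equation}

The average of $(1\mp s)^2/j(\pm s)$ over the two signs is $E(s)$. Comparing
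Taylor coefficients gives
$(1-\frac34s^2)E(s)\le1+\frac34s^2-\frac{11}{12}s^4$. So the left side of
\eqref{eq:w1} is at most
\[
 \int_0^1(1-z)^2KE(s)\,dz
 \le\mu_0+\tfrac34\mu_2\beta^2-\tfrac{11}{12}\mu_4\beta^4 .
\]
The right side increases on $0\le\beta\le1$ and equals $0.4080\ldots$ at
$\beta=1$. This proves \eqref{eq:w1}.

By the first inequality in \eqref{eq:K1}, the left side of \eqref{eq:w2} is at
most
\[
 \int_0^1(1-z)^2K\Bigl(\tfrac{32}9E(s)+\tfrac{16}3(1-z)\beta\sinh s
 +(1-z)^2\beta^2\Bigl(\frac1{j(s)}+\frac1{j(-s)}\Bigr)\Bigr)dz .
\]
The first term contributes at most $\frac{32}9\cdot0.41<1.46$. For the second,
use \eqref{eq:K2} and $(1-\frac34s^2)\sinh s\le s$. For the third, use
\eqref{eq:K1}. Together they contribute at most
\[
 \Bigl(\tfrac{16}3(\mu_1-\mu_2)+2(\mu_0-2\mu_1+\mu_2)\Bigr)\beta^2
 \le0.748\,\beta^2 .
\]
This proves \eqref{eq:w2}.

Since $j\le1$, we have $J/P_i^2\le e^{-z^2/4}e^s/(1-s)$. The even part of
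$e^s/(1-s)$ is $E(s)/(1-s^2)\le E(z)/(1-z^2)$, and
\[
 E(z)\le1+\tfrac32z^2+\tfrac14z^4\le(1+\tfrac54z^2)e^{z^2/4}.
\]
So the left side of \eqref{eq:w3} is at most $\mu_0+\frac54\mu_2<0.453$.

For \eqref{eq:w4}, write
\[
 \frac{e^y}{1-y}=1+2y+\frac{y^2}{1-y}\Bigl(2+\frac{e^y-1-y}{y^2}\Bigr).
\]
The last factor is at most $e$ for $0\le y\le1$, and at most $5/2$ for $y\le0$.
Put $M_k=\int_0^1z^ke^{-z^2/4}dz$. Then the left side of \eqref{eq:w4} is at
most $M_0+\beta^2(M_0-4M_1+I(\beta))$, where
\[
 I(\beta)=\frac12\int_0^1z^2e^{-z^2/4}
 \Bigl(\frac{e(1-\beta)^2}{1-\beta z}+\frac{5(1+\beta)^2}{2(1+\beta z)}\Bigr)dz .
\]
The integrand is convex in $\beta$, so $I(\beta)\le\max\{I(0),I(1)\}$. The
bound $e^{-z^2/4}\le1-z^2/4+z^4/32$ gives $M_0<0.923$ and $M_2<0.288$. It also
gives
\begin{align*}
 I(0)&=\tfrac12(e+\tfrac52)M_2<0.76,\\
 I(1)&\le5\Bigl((\log2-\tfrac12)-\tfrac14(\log2-\tfrac7{12})
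 +\tfrac1{32}(\log2-\tfrac{37}{60})\Bigr)<0.841 .
\end{align*}
As $4M_1=8(1-e^{-1/4})>1.769$, the coefficient of $\beta^2$ is negative. This
proves \eqref{eq:w4}.
\end{proof}

Let $\bL u=\Delta_{\R^{n+1}}u-\inner X{Du}$ be the ambient drift Laplacian. The
first identity in the next lemma is Reilly's formula.

\begin{lemma}\label{lem:extension}
Suppose $S\le2$ and $\Sigma$ is not a hyperplane. Let $\Omega$ be the component
of $\R^{n+1}\setminus\Sigma$ into which $N$ points. Let $h\in C^\infty(\Sigma)$
have $h,\nabla h,\nabla^2h,\cL h\in L^2$. Then there is
$u\in H^1(\Omega)\cap C^\infty(\overline\Omega)$ with $\bL u=-u$ and
$u|_\Sigma=h$. Its Hessian $U=D^2u$ lies in $L^2(\Omega)$, its normal
derivative $w=D_Nu$ lies in $L^2(\Sigma)$, and
\begin{align}
 \int_\Omega|U|^2\rho&=(w,2\cL h+h)-(A\nabla h,\nabla h),\label{eq:reilly}\\
 \int_\Omega\inner U{D\widehat V}\rho&=(w,\cL h)-(A\nabla h,\nabla h).
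 \label{eq:harmonic}
\end{align}
Here $\widehat V=(1-z)\nabla h(x)$ in the collar and $\widehat V=0$ elsewhere.
\end{lemma}

\begin{proof}
First let $u\in H^1(\Omega)$ be any solution. It is smooth up to $\Sigma$ by
elliptic regularity, and $W=Du$ satisfies $\bL W=D\bL u+Du=0$. On $\Sigma$,
\eqref{eq:shrinker} gives $\bL u=\cL h+U(N,N)$. Hence
\[
 D_NW=\nabla w+A\nabla h-(\cL h+h)N .
\]
Let $\phi$ be a standard ambient cutoff for a large ball. Multiply $\bL W=0$ by
$\phi^2W$ and integrate by parts, first in $\Omega$ and then on $\Sigma$:
\begin{multline*}
 \int_\Omega\bigl(\phi^2|U|^2+2\phi\,U(D\phi,W)\bigr)\rho\\
 =(\phi^2w,2\cL h+h)-(\phi^2A\nabla h,\nabla h)+2(\phi w\nabla\phi,\nabla h).
\end{multline*}
Since $J\ge3/4$ for $z\le1/2$, integration along the normal segments gives
$\|\phi w\|^2\le C(1+\|\phi U\|_{L^2(\Omega)})$, with $C$ independent of the
radius of the ball. Thus $\|\phi U\|_{L^2(\Omega)}$ and $\|\phi w\|$ stay
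bounded as $\phi\to1$, and \eqref{eq:reilly} follows.

In a principal frame,
\begin{equation}\label{eq:DV}
 D_{e_i}\widehat V=\frac{1-z}{P_i}
 \bigl(\nabla_{e_i}\nabla h+\kappa_i(\nabla_ih)N\bigr),\qquad
 D_N\widehat V=-\sqrt2\,\nabla h .
\end{equation}
As $P_i\ge1-z$, the field $\widehat V$ is locally Lipschitz and lies in
$H^1(\Omega)$. Multiplying $\bL W=0$ by $\phi^2\widehat V$ gives
\eqref{eq:harmonic} in the same way.

It remains to prove existence. The function $(1-2z)_+h$ is an $H^1$ extension
of $h$, and $H^1_0(\Omega)\subset L^2(\Omega)$ is compact for the Gaussian
weight. By the Fredholm alternative it suffices to show that $h=0$ forces
$u=0$. In that case $u$ is affine by \eqref{eq:reilly}. It vanishes on
$\Sigma$, which is not a hyperplane, so $u=0$.
\end{proof}

\section{Proof of the spectral theorem}\label{sec:spectral}

Theorem~\ref{thm:spectral} is classical for a hyperplane. Assume that $\Sigma$
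is not a hyperplane, that $S\le2$, and that the theorem fails. By
Lemma~\ref{lem:basic} and Theorem~\ref{thm:half}, there is a nonconstant
$f\in H^1$ with
\[
 \cL f=-\lambda f,\qquad \lambda=\lambda_\rho(\Sigma)\in[\tfrac12,1],\qquad
 \int_\Sigma fX\rho\,d\mu=0 .
\]
Put $\delta=1-\lambda$. By \eqref{eq:bochner}, $\nabla^2f\in L^2$. Since
$\cL X=-X$, we have $(\nabla f,\nabla\ell)=0$ for each linear function $\ell$.
That is, $\nabla f$ has mean zero as a map to $\R^{n+1}$.

For a tangent field $Z$ and a function $\chi$,
\begin{equation}\label{eq:split}
 D_{e_i}(Z+\chi N)=(\nabla_{e_i}Z-\chi Ae_i)+\inner{AZ+\nabla\chi}{e_i}N .
\end{equation}
Let $\psi_0\in H^1$ minimize
$\|\nabla^2f-\chi A\|^2+2\|A\nabla f+\nabla\chi\|^2$ over $\chi\in H^1$. This
functional is coercive, by the Poincar\'e inequality and $S\not\equiv0$. So
$\psi_0$ exists, and it is smooth. Let $y_0\in\R^{n+1}$ be the weighted mean of
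$\nabla f+\psi_0N$, and set
\begin{gather*}
 \ell=\inner{y_0}X,\qquad h=f-\ell,\qquad V=\nabla h,\qquad F=\nabla^2h,\\
 \psi=\psi_0-\inner{y_0}N,\qquad Y=V+\psi N,\qquad
 G=F-\psi A,\qquad \gamma=AV+\nabla\psi .
\end{gather*}
Then $Y=\nabla f+\psi_0N-y_0$ has mean zero, and $G$ and $\gamma$ are the
tangential and normal parts of its derivative. Finally, put
\[
 \Theta=\|G\|^2+2\|\gamma\|^2,\qquad \Pi=(AV,\gamma),\qquad
 \Gamma=\delta\|\nabla f\|^2\ge0 .
\]
The Poincar\'e inequality for the components of $Y$ gives
\begin{equation}\label{eq:crude}
 0<\lambda\|\nabla f\|^2\le\lambda\|Y\|^2\le\Theta .
\end{equation}

We will define a quantity $T$ and prove the incompatible inequalities
$\lambda T\ge\frac83\Theta$ and $\lambda T\le2.6\,\Theta$. We begin with
estimates on $\Sigma$.

\begin{lemma}\label{lem:intrinsic}
For every $W\in H^1(\Sigma;\R^{n+1})$,
\begin{equation}\label{eq:weak}
 \int_\Sigma\sum_i\inner{D_{e_i}W}{Ge_i+2\gamma_iN}\rho\,d\mu
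 =(W,3A\gamma-\delta\nabla f).
\end{equation}
Moreover,
\begin{equation}\label{eq:relations}
 3\Pi=\Theta+\Gamma,\qquad (F,G)=\Pi-\Gamma,\qquad \|F\|^2=\|AV\|^2-\Gamma,
\end{equation}
and
\begin{equation}\label{eq:intrinsic}
 \|V\|^2+\tfrac12\|AV\|^2\le
 0.54\|G\|^2+0.98\|\gamma\|^2+1.2\,\Pi-0.35\|A\gamma\|^2+\frac\delta\lambda\Theta .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:div} and the Euler--Lagrange equation of $\psi_0$,
\begin{equation}\label{eq:system}
 \dv F=\delta\nabla f-A^2V,\qquad \dv G=\delta\nabla f-A\gamma,\qquad
 2\dv\gamma=-\inner AG .
\end{equation}
The last two equations and \eqref{eq:split} give \eqref{eq:weak}. Taking $W=Y$
gives $\Theta=3\Pi-\Gamma$. Pairing the first two equations with $V$ gives the
rest of \eqref{eq:relations}. Taking $W$ constant shows that $Z:=A\gamma$ has
mean zero. In particular $(\nabla f,Z)=(V,Z)=\Pi$.

Next we bound the derivative of $Z$. In a principal frame, the Codazzi
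equations give $\nabla_i\gamma_j-\nabla_j\gamma_i=(\kappa_j-\kappa_i)G_{ij}$.
With \eqref{eq:system} this yields $|d\gamma|^2+(\dv\gamma)^2\le S|G|^2$. So by
\eqref{eq:bochner},
\[
 \|\nabla\gamma\|^2\le2\|G\|^2-\|\gamma\|^2+\|Z\|^2 .
\]
Similarly,
\[
 \nabla_iZ_j-\nabla_jZ_i=\kappa_j\nabla_i\gamma_j-\kappa_i\nabla_j\gamma_i,
 \qquad \dv Z=\sum_i\kappa_i\nabla_i\gamma_i .
\]
Hence $|dZ|^2+(\dv Z)^2\le S|\nabla\gamma|^2$ by Cauchy--Schwarz. Using
\eqref{eq:split}, \eqref{eq:bochner} and $|AZ|^2\le2|Z|^2$, we obtain
\[
 \|DZ\|^2=\|\nabla Z\|^2+\|AZ\|^2\le2\|\nabla\gamma\|^2+3\|Z\|^2
 \le4\|G\|^2-2\|\gamma\|^2+5\|Z\|^2 .
\]
Also, by \eqref{eq:system},
\[
 (DY,DZ)=(G,\nabla Z)+(\gamma,AZ)=2\|Z\|^2-\delta\Pi,\qquad (Y,Z)=\Pi .
\]

Apply the Poincar\'e inequality to $Y-Z/10$, and discard
$\lambda\|Z\|^2/100$ from the smaller side. Since $\lambda+\delta=1$, the result
is
\[
 \lambda\|Y\|^2\le1.04\|G\|^2+0.98\|\gamma\|^2+0.2\,\Pi-0.35\|Z\|^2 .
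\]
By \eqref{eq:crude}, $\delta\|Y\|^2\le\delta\Theta/\lambda$. Finally,
\eqref{eq:relations} gives
\[
 2\|\psi\|^2\ge\|\psi A\|^2=\|F-G\|^2=\|AV\|^2+\|G\|^2-2\Pi+\Gamma,
\]
so $\|V\|^2+\frac12\|AV\|^2\le\|Y\|^2-\frac12\|G\|^2+\Pi$. Inserting the
bounds for $\lambda\|Y\|^2$ and $\delta\|Y\|^2$ proves \eqref{eq:intrinsic}.
\end{proof}

We now turn to the two collars. On each we use the normal pointing into it, so
that \eqref{eq:J} applies. Passing from one collar to the other changes the
signs of $N$, $b$ and $\gamma$. It leaves $V$, $F$, $G$, $A\gamma$ and
\eqref{eq:weak} unchanged. For a function $\Phi$ on the two collars, write
\[
 \tube\Phi=\frac12\sum_{\text{collars}}\int_\Sigma\int_0^1\Phi J\,dz\,\rho\,d\mu .
\]
By Lemma~\ref{lem:tube}, this is $2^{-1/2}$ times the Gaussian integral of
$\Phi$ over their union. In a principal frame, define
\begin{gather*}
 \Psi_{ij}=(1-z)\Bigl(\frac{4P_i}{3J}G_{ij}+\frac{F_{ij}}{P_i}\Bigr),\qquad
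 \xi_i=\frac{(1-z)Q_i}J\gamma_i-\frac{\sqrt2(1-b_i)}{P_i}V_i,\\
 \zeta=\frac{\sqrt2\,\delta(1-z)^2}{3J}\nabla f,\qquad
 T=\tube{|\Psi|^2+\tfrac12|\xi+\zeta|^2}.
\end{gather*}
Lemma~\ref{lem:weights} shows that $T$ is finite.

\begin{lemma}\label{lem:lower}
We have $\lambda T\ge\frac83\Theta$.
\end{lemma}

\begin{proof}
Extend $h$ to both sides of $\Sigma$ by Lemma~\ref{lem:extension}. This gives
$u\in H^1(\R^{n+1})$, with inward normal derivatives $w_+$ and $w_-$. Since
$\bL\ell=-\ell$ on $\R^{n+1}$, Green's formula yields
\[
 (w_++w_-,\ell)=-\int_{\R^{n+1}}\bigl(\inner{Du}{D\ell}-u\ell\bigr)\rho=0 .
\]
Put
\[
 \mathcal E=2^{-1/2}\int_{\R^{n+1}\setminus\Sigma}|U|^2\rho,\qquad
 \sigma=-2^{-1/2}(w_++w_-,f).
\]
In the collars write $U_{ij}=U(e_i,e_j)$ and $m_i=U(e_i,N)$. Add
\eqref{eq:reilly} over the two sides, and do the same with
\eqref{eq:harmonic}. The terms containing $A$ cancel. Using
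$\cL h=-\lambda f+\ell$, \eqref{eq:DV} and
$(1-z)\kappa_i/P_i-\sqrt2=-\sqrt2(1-b_i)/P_i$, we find
\begin{align}
 (2\lambda-1)\sigma&=\mathcal E,\label{eq:E}\\
 \lambda\sigma&=\tube{\textstyle\sum_{i,j}\frac{1-z}{P_i}F_{ij}U_{ij}
 -\sum_i\frac{\sqrt2(1-b_i)}{P_i}V_im_i}.\label{eq:first}
\end{align}

A second identity for $U$ comes from \eqref{eq:weak}. Work in one collar, and
put
\[
 R=2A\gamma-\tfrac23\delta\nabla f,\qquad
 W_z(x)=Du\bigl(x+zN(x)/\sqrt2\bigr),\qquad q(z)=(W_z,R).
\]
The field $R$ is tangent, so $q(0)=(V,R)=\frac23\Theta$ by
\eqref{eq:relations}, and $q'(z)=2^{-1/2}(m,R)$. Since $J\ge1-z^2$ and
$U\in L^2$, we have $W_z\in H^1(\Sigma)$ for almost every $z$, and
$\int_0^1(1-z)q'(z)^2dz<\infty$. The latter implies $(1-z)^2q(z)\to0$ as
$z\to1$. Therefore
\[
 q(0)=\int_0^1\bigl(2(1-z)q(z)-(1-z)^2q'(z)\bigr)\,dz .
\]
As $D_{e_i}W_z=P_iUe_i$, \eqref{eq:weak} gives
\[
 q(z)=\frac23\int_\Sigma\sum_iP_i\Bigl(\sum_jG_{ij}U_{ij}+2\gamma_im_i\Bigr)\rho\,d\mu .
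\]
Substitute this, note that
$2^{-1/2}R_i=2b_i\gamma_i-\frac{\sqrt2}3\delta\nabla_if$, and average over the
two collars. We obtain
\begin{equation}\label{eq:second}
 \tfrac23\Theta=\tube{\textstyle\sum_{i,j}\frac{4(1-z)P_i}{3J}G_{ij}U_{ij}
 +\sum_i\bigl(\frac{(1-z)Q_i}J\gamma_i+\zeta_i\bigr)m_i}.
\end{equation}

Since $\Theta>0$, it follows that $\mathcal E>0$. By \eqref{eq:E} and
$\lambda\ge1/2$ we then have $\sigma>0$. As $\lambda^2\ge2\lambda-1$, this gives
$\lambda\sigma\ge\mathcal E/\lambda$. Add \eqref{eq:first} and
\eqref{eq:second}, and use $|U|^2\ge\sum U_{ij}^2+2|m|^2$:
\[
 \frac23\Theta+\frac{\mathcal E}\lambda
 \le\tube{\textstyle\sum_{i,j}\Psi_{ij}U_{ij}+\inner{\xi+\zeta}m}
 \le\sqrt{\mathcal ET}\le\frac{\mathcal E}\lambda+\frac{\lambda T}4 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:upper}
We have $\lambda T\le2.6\,\Theta$.
\end{lemma}

\begin{proof}
Let $T_0=\tube{|\Psi|^2+\frac12|\xi|^2}$. Expand $|\Psi|^2$. In the mixed term
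the factors $J$ and $P_i$ cancel, so \eqref{eq:w1} and \eqref{eq:w3} give
\[
 \tube{|\Psi|^2}\le0.73\|G\|^2+\tfrac89(F,G)+0.453\|F\|^2 .
\]
The mixed term of $\frac12J\xi_i^2$ is
\[
 -\sqrt2(1-z)(1-b_i)\Bigl(\frac83-\frac{2(1-z)b_i}{1-zb_i}\Bigr)\gamma_iV_i .
\]
Its average with the same expression at $(-b_i,-\gamma_i)$ is
\[
 (1-z)\Bigl(\frac83+2(1-z)-\frac{2(1-z)^2zb_i^2}{1-z^2b_i^2}\Bigr)\kappa_i\gamma_iV_i .
\]
The integral of this over $[0,1]$ is $(2-\tau_i)\kappa_i\gamma_iV_i$, where
\[
 0\le\tau_i\le2\int_0^1\frac{z(1-z)^2}{1+z}\,dz=2(\mu_1-\mu_2)<\frac18 .
\]
Now $-\tau_i\kappa_i\gamma_iV_i\le\frac1{32}(\gamma_i-\kappa_iV_i)^2$. Together
with \eqref{eq:w2} and \eqref{eq:w4}, this gives
\[
 \tube{\tfrac12|\xi|^2}\le1.46\|\gamma\|^2+\tfrac38\|A\gamma\|^2+2\Pi
 +\tfrac1{32}\|\gamma-AV\|^2+0.923\|V\|^2 .
\]

Since $\|AV\|^2\le2\|V\|^2$, we have
\[
 0.923\|V\|^2+(0.453+\tfrac1{32})\|AV\|^2\le0.95\bigl(\|V\|^2+\tfrac12\|AV\|^2\bigr).
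\]
Add the estimates for $\Psi$ and $\xi$ and use \eqref{eq:relations}, which also
shows that $\Pi\ge0$:
\[
 T_0\le0.73\,\Theta+\tfrac1{32}\|\gamma\|^2+\tfrac38\|A\gamma\|^2
 +2.83\,\Pi-1.34\,\Gamma+0.95\bigl(\|V\|^2+\tfrac12\|AV\|^2\bigr).
\]
Inserting \eqref{eq:intrinsic}, we get
\begin{align*}
 T_0\le{}&0.73\,\Theta
 +\bigl(0.513\|G\|^2+0.963\|\gamma\|^2+0.0425\|A\gamma\|^2\bigr)\\
 &+\bigl(3.97\,\Pi-1.34\,\Gamma\bigr)+\frac\delta\lambda\Theta .
\end{align*}
The first bracket is at most $0.53\,\Theta$, because
$\|A\gamma\|^2\le2\|\gamma\|^2$. The second is at most $1.33\,\Theta$, because
$3\Pi=\Theta+\Gamma$. Hence
\[
 \lambda T_0\le(2.6\lambda+\delta)\Theta=(2.6-1.6\delta)\Theta .
\]

It remains to include $\zeta$. Since $J\ge1-z$, \eqref{eq:crude} gives
\[
 \lambda\tube{\tfrac12|\zeta|^2}
 \le\frac{\delta^2}9\lambda\|\nabla f\|^2\int_0^1(1-z)^3dz
 \le\frac{\delta^2}{36}\Theta .
\]
By the triangle inequality and the concavity of the square root,
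\[
 \sqrt{\lambda T/\Theta}\le\sqrt{2.6-1.6\delta}+\frac\delta6
 \le\sqrt{2.6}-\frac{0.8\,\delta}{\sqrt{2.6}}+\frac\delta6\le\sqrt{2.6}.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:spectral}}]
Lemmas~\ref{lem:lower} and~\ref{lem:upper} give
$\frac83\Theta\le2.6\,\Theta$. This is impossible, since $\Theta>0$ by
\eqref{eq:crude}. So the eigenfunction $f$ does not exist.
\end{proof}

\section{Proof of the pinching theorems}\label{sec:pinching}

\begin{lemma}\label{lem:sign}
If $S\le2$, then $H$ does not change sign.
\end{lemma}

\begin{proof}
Suppose that it does. We start with the test function of Li--Zhao~\cite{LZ}.
By \eqref{eq:H}, $H\in H^1$. Testing $\cL H=(1-S)H$ with
$H_\pm=\max\{\pm H,0\}$ gives $\|\nabla H_\pm\|^2=((S-1)H_\pm,H_\pm)$. Choose
$c>0$ so that $\varphi=H_+-cH_-$ has mean zero. By Theorem~\ref{thm:spectral},
\[
 \|\varphi\|^2\le\|\nabla\varphi\|^2=((S-1)\varphi,\varphi).
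\]
Thus $S=2$ wherever $H\ne0$. That set is dense by unique continuation, so
$S\equiv2$ and $\cL H=-H$. By Theorem~\ref{thm:spectral} again,
$H=\inner Xv$ for some $v\in\R^{n+1}$.

It follows that $\nabla H=v^T$ and $\nabla^2H=\inner vNA$. Pair the formula for
$\nabla^2H$ in \eqref{eq:H} with $A$. Since $S\equiv2$, we get
\[
 2\inner vN=2-H\operatorname{tr}A^3 .
\]
So $\inner vN=1$ on the nonempty set $\mathcal Z=\{H=0\}$. Moreover
$X^T=X+HN$, and hence
\[
 \inner{X^T}{\nabla H}=(1+\inner vN)H .
\]
Therefore the flow of $-X^T$ preserves $\mathcal Z$. On $\mathcal Z$ we have
$X^T=X$, so this flow is $x\mapsto e^{-t}x$. As $\mathcal Z$ is closed in
$\R^{n+1}$, it contains the origin.

At the origin $v^T=\nabla H=AX^T=0$ and $\inner vN=1$, so $|v|=1$.
Consequently $N=v$ and $\nabla H=0$ at every point of $\mathcal Z$. But
$\cL H\le0$ on $\{H>0\}$, and Hopf's lemma gives $\nabla H\ne0$ at any boundary
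point of this set that is touched by an interior ball. This is a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Combine Lemma~\ref{lem:sign} with Theorem~\ref{thm:convex}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:beyond}}]
We use three known facts about the entropy of a properly embedded
self-shrinker.
\begin{enumerate}
\item It equals $(2\pi)^{-n/2}\int_\Sigma\rho\,d\mu$
\cite[Lemma~7.10]{CM}.
\item If it is sufficiently close to $1$, depending only on $n$, then $\Sigma$
is a hyperplane. This is a consequence of the local regularity
theorem~\cite{White}.
\item Given $n$, $\Lambda$ and $C$, there is $R$ with the following property:
if the entropy is at most $\Lambda$, and $H\ge0$ and $|A|\le C$ on
$\Sigma\cap B_R$, then $\Sigma$ is a hyperplane or a generalized round cylinder
\cite[Theorem~0.1]{CIM}.
\end{enumerate}

Suppose that $\Sigma_j$ are nonstandard properly embedded self-shrinkers with
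$S\le2+1/j$. Lemma~\ref{lem:tube} applies to all of them with $r=1/\sqrt3$. The
weighted Jacobian of the normal coordinates is uniformly positive for
$|t|\le r/2$, and $\R^{n+1}$ has finite Gaussian volume. By (1), the entropies
are therefore uniformly bounded, and so are the area ratios. Each $\Sigma_j$
meets $\overline B_{\sqrt n}$, because $\int(|X|^2-n)\rho\,d\mu=0$.

By the curvature bound and the uniform tubes, a subsequence converges locally
smoothly, with multiplicity one, to a nonempty properly embedded solution
$\Sigma$ of \eqref{eq:shrinker} with $S\le2$. The Gaussian areas converge as
well. The Poincar\'e inequality of Theorem~\ref{thm:half} passes to the limit,
so $\Sigma$ is connected. By Theorem~\ref{thm:main} it is standard.

If $\Sigma$ is a hyperplane, then (2) applies to $\Sigma_j$ for large $j$.
Otherwise $H$ is a nonzero constant on $\Sigma$, and (3) applies for large $j$
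after a choice of normal. Both cases contradict the choice of $\Sigma_j$.
\end{proof}

\section{Concluding remarks and related problems}\label{sec:remarks}

Besides its role in Theorems~\ref{thm:half} and~\ref{thm:convex}, embeddedness
enters in two places. It provides the two domains whose boundary curvature
terms cancel in Lemma~\ref{lem:lower}, and it gives the collars of
Lemma~\ref{lem:tube}. The width of these collars depends on $\sup S$, so our
argument does not prove Yau's conjecture for general self-shrinkers.

Since $\lambda_\rho\le1$, the constant $2$ is the largest that the criterion
$S<1+\lambda_\rho$ of \cite{LZ} can give. Corollary~\ref{cor:beyond} shows that
it is not the optimal pinching constant in any fixed dimension. However, the
proof gives no estimate for $\varepsilon(n)$, and we do not know whether $2$ is
the best constant valid in all dimensions.

\begin{problem}
Can $\varepsilon(n)$ in Corollary~\ref{cor:beyond} be chosen independently of
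$n$?
\end{problem}

The immersed counterpart of Lemma~\ref{lem:sign} is also left open.

\begin{problem}
Let $\Sigma^n\to\R^{n+1}$ be a complete properly immersed two-sided
self-shrinker with $S\le2$. Must $H$ have a fixed sign?
\end{problem}

A positive answer would give the Chern-type conjecture stated in \cite{LZ} with
$c(n)=1$.

\end{document}
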